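\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}


\begin{document}
\title[Stable Fourier phase retrieval at linear sparsity]{Stable Recovery from Fourier Magnitudes in Polynomial Time at Linear Sparsity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the recovery of a sparse signal of length $N$ from the magnitudes of its $2N$-point Fourier transform, without masks. For signals with continuous values, the known polynomial-time guarantees stop at sparsity $N^{1/2-o(1)}$ for exact data and at $N^{1/4-o(1)}$ for noisy data. We give a polynomial-time decoder that succeeds up to sparsity $cN$. The support is random and unknown, and the nonzero entries follow an arbitrary unknown real or complex distribution of bounded dynamic range. The decoder is stable: simultaneously for all noise vectors, its error is at most a fixed power of $N$ times the noise. The proof combines a support detector that gains a logarithmic factor from the edge of the autocorrelation with a multiscale stability estimate for truncated convolutions.
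\end{abstract}

\maketitle

\section{Introduction}

Let $x\in\C^N$, and let $Fx\in\C^{2N}$ be the unitary discrete Fourier transform of $x$ padded with $N$ zeros. We observe
$$
b=|Fx|+e,
$$
where $e\in\R^{2N}$ is noise. The magnitudes $|Fx|$ carry the same information as the aperiodic autocorrelation of $x$. They do not change under multiplication by a unimodular scalar, translation, or conjugate reflection. Viewing signals as finitely supported sequences on $\Z$, we write $\dist(y,x)$ for the $\ell_2$ distance modulo these operations. A general $x$ shares its magnitudes with exponentially many inequivalent signals. The {\em sparse Fourier phase retrieval problem} is to recover $x$ when it has only $k$ nonzero entries, at unknown positions.

For Gaussian measurements, Gao, Wang and Xu \cite{GWX} proved that ${\mathcal O}(k\log(N/k))$ magnitudes give stable and instance optimal recovery; see \cite{XX} for the complex case. Their decoder minimizes the $\ell_1$ norm over a nonconvex set and has no polynomial bound on its running time. Efficient decoders exist if one may design the measurement matrix \cite{IVW}. In diffraction experiments, however, the matrix is $F$. This leads to the question addressed here: {\em how large can $k$ be if $x$ is to be recovered from $|Fx|$ stably and in polynomial time?}

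The closest earlier work is by Jaganathan, Oymak and Hassibi \cite{JOH}. They showed that uniqueness holds for almost all signals with aperiodic support, up to $k=N-1$. For a Bernoulli support with independent values from a continuous distribution, their algorithm recovers $x$ when $k={\mathcal O}(N^{1/2-\epsilon})$. They proved a noise-robust version for $k={\mathcal O}(N^{1/4-\epsilon})$. The square root also limits semidefinite approaches \cite{JOH13} and the multidimensional algorithm of \cite{NW}. Beyond it, almost every lag of the autocorrelation mixes many pairs of entries, and the zero pattern used by combinatorial methods disappears. Integer signals with exact data can be treated by factoring polynomials (see \cite{SSL}), but this does not apply to continuous values. For the periodic problem, the quantitative stability bounds of Zhang and Zhang \cite{ZZ} likewise reach $k={\mathcal O}(\sqrt N)$, with a given support constraint.

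We show that the square root is not a barrier. Let the entries of $x$ be independent and identically distributed, nonzero with probability $p$, and of modulus between $1$ and $\mu$ when nonzero. Theorem \ref{main} gives a deterministic polynomial-time decoder $\Delta$ and constants $p_0,C_0$, depending only on $\mu$, with the following property. If $N^{-3/4}\le p\le p_0$, then with probability at least $1-C_0p^{1/4}$,
$$
\dist(\Delta(b),x)\le N^{C_0}\bigl\|b-|Fx|\bigr\|_2+\epsilon\qquad\mbox{for all } b\in\R^{2N},
$$
where $\epsilon$ is the requested numerical accuracy. Thus $k\approx pN$ may be proportional to $N$. In that case the number of magnitudes is ${\mathcal O}(k)$, and ${\mathcal O}(\log N)$ bits of each give inverse-polynomial error. The limitations of the theorem are listed in Remark \ref{limits}.

The decoder reads the autocorrelation from the largest lag inward. This order comes from backtracking for the turnpike problem \cite{SSL}, and our initial step is a collision-free argument of the kind used in \cite{JOH,RCLV}. The resulting wave of reconstruction resembles seeded compressed sensing \cite{KMSSZ}. Two further ingredients carry it to linear sparsity.

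The first concerns the support. An entry at the front of the wave contributes energy about $p$ to each later lag. After $j$ lags, the entries not yet decoded create interference of variance about $p^2j$. Weighting lag $j$ by $1/j$ therefore gives a signal-to-noise ratio of order $p^{-1}\sum 1/j$. The logarithmic growth of this sum allows every decision to be correct at a fixed density.

The second concerns the values, since errors can grow exponentially under successive substitution. We prove that the linearized problem on the support amplifies errors only polynomially, away from a short zone behind the front. The proof uses the random paving theorem of Bourgain and Tzafriri, after discarding the frequencies at which pieces of the signal are large.

\section{Auxiliary Results}

\begin{definition}{\rm
A {\em $(p,\mu)$-random signal} has independent, identically distributed entries $x_j\in\C$ such that $\PP(x_j\ne0)=p$, and $1\le|x_j|\le\mu$ whenever $x_j\neq0$.}
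\end{definition}

Throughout, $x$ is such a signal and $p\ge N^{-3/4}$. Constants $C,c>0$, and those implied by $\lesssim$ and ${\mathcal O}(\cdot)$, depend only on $\mu$ unless stated otherwise. We fix a large constant $\kappa=\kappa(\mu)$, and then assume that $p$ is small in terms of $\mu$ and $\kappa$. In particular $N$ is large.

Condition on the positions and values of the first and last nonzero entries, and translate these positions to $0$ and $n$. Then $x_1,\ldots,x_{n-1}$ are independent with the original law. We assume $n\ge N/3$, which fails with probability at most $Ce^{-cpN}$. For a sequence $y$ supported in $[0,n]$ put $\tilde y_j:=\overline{y_{n-j}}$, and set
$$
u:=x,\qquad v:=\tilde x,\qquad w:=u*v .
$$
The sequence $w_0,w_1,\ldots$ lists the autocorrelation starting from its extreme lag.

A pair of sequences $f=(h,g)$ is {\em adapted} if $\supp h\subseteq\supp u$ and $\supp g\subseteq\supp v$. We write $f_a=(h_a,g_a)$ and
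$$
Jf:=h*v+u*g .
$$
The $\ell_2$ norm over an interval $I$ is denoted by $\|\cdot\|_I$. Finally, let $T_0:=\lceil p^{-5/4}\rceil$. Then $T_0\le n/100$, and
\begin{equation}\label{poly}
t\le(pt)^5\qquad\mbox{for } t\ge T_0 .
\end{equation}

Besides Bernstein's inequality, we use three known results.

\begin{theorem}[\cite{Ta}]\label{tal}
Let $X_i$ be independent complex variables with $|X_i|\le2\mu$. Let $G$ be convex and $\gamma$-Lipschitz for the $\ell_2$ norm. Then $\PP(|G(X)-\E G(X)|>s)\le Ce^{-cs^2/\gamma^2}$.
\end{theorem}

\begin{theorem}[\cite{dM}]\label{dec}
Let $(X_i)$ be independent, let $(X_i')$ be an independent copy, and let the functions $G_{ij}$ take values in a Banach space. For an absolute constant $C$,
$$
\PP\Bigl(\Bigl\|\sum_{i\ne j}G_{ij}(X_i,X_j)\Bigr\|>s\Bigr)\le C\,\PP\Bigl(C\Bigl\|\sum_{i\ne j}G_{ij}(X_i,X_j')\Bigr\|>s\Bigr).
$$
\end{theorem}

\begin{theorem}[\cite{BT,Tr}]\label{pav}
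For all $\delta,\alpha>0$ there are $p_*>0$ and $r_*$ with the following property. Let $G$ be an $r\times r$ matrix with $r\ge r_*$, $\|G\|\le1$ and $\max|G_{ij}|\le(\log r)^{-2}$. Let $P$ be diagonal, with independent $\{0,1\}$ entries of means at most $p_*$. Then $\PP(\|PGP\|>\delta)\le r^{-\alpha}$.
\end{theorem}

This form of Theorem \ref{pav} follows by Markov's inequality from the bound in \cite{Tr} on the moment of order $2\lceil\log r\rceil$.

The next lemma is our main technical tool. It bounds a block of an adapted pair by the data, the earlier entries, and a very small multiple of the current and later entries.

\begin{lemma}\label{local}
With probability at least $1-Cp$, the following holds for all integers $A,L$ with
$$
T_0\le A\le0.6n,\qquad \frac{(pA)^{1/4}}{20p}\le L\le \frac A{10},
$$
and all adapted pairs $f$:
\begin{equation}\label{eq:local}
\begin{split}
\|f\|_{[A,A+L)}\le{}& C\|Jf\|_{[0,A+3L)}+Ce^{-c\kappa^2}\|f\|_{[A,A+3L)}\\
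&+C\kappa\sum_{l\ge1}l^2\|f\|_{[A-lL,\,A-(l-1)L)} .
\end{split}
\end{equation}
The constants $C,c$ do not depend on $\kappa$.
\end{lemma}

The proof is given in the Appendix.

\section{Stable Recovery from Fourier Magnitudes}

\subsection{Stability Results}
We begin with the two ends of the signal.

\begin{lemma}\label{seed}
With probability at least $1-Cp^{1/4}$:
\begin{enumerate}
\item[(i)] the supports of $u$ and $v$ are disjoint in $[1,2T_0]$;
\item[(ii)] in $(\supp u\cup\supp v)\cap[0,2T_0]$, a relation $a_1+a_2=a_3+a_4$ forces $\{a_1,a_2\}=\{a_3,a_4\}$;
\item[(iii)] $x_{j_*}\ne0$ for some $j_*\in[0.45n,0.55n]$.
\end{enumerate}
In particular, each $j\le 2T_0$ has at most one representation $j=a+a'$ with $a\in\supp u$ and $a'\in\supp v$.
\end{lemma}

\begin{proof}
A violation of (i) or (ii) involves $r\in\{2,3,4\}$ distinct nonzero interior entries of $x$ whose positions satisfy one of boundedly many nontrivial linear equations. The expected number of violations is $\lesssim\sum_{r=2}^4T_0^{r-1}p^r\lesssim p^{1/4}$. Property (iii) fails with probability at most $e^{-cpn}$.
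\end{proof}

For an integer $t\in[T_0,0.6n]$, introduce three lengths
$$
D_t:=\frac{(pt)^{1/4}}{p},\qquad m_t:=\Bigl\lceil\frac{(pt)^{1/2}}{p}\Bigr\rceil,\qquad \ell_t:=\Bigl\lceil\frac{(pt)^{3/4}}{p}\Bigr\rceil\le\frac t{100}.
$$
For $B\in\{\sqrt\kappa,\kappa\}$, define an increasing weight, a norm and a tolerance by
$$
\Theta_t(a):=\Bigl(\frac{t(a+1)}{t-a}\Bigr)^B,\qquad \wn{f}_t:=\max_{0\le a<t}\frac{|f_a|}{\Theta_t(a)},\qquad \theta_t:=\Bigl(\frac{D_t}{t^2}\Bigr)^B .
$$
We may assume $B\ge2000$. If $a+a'<t$, one of $a,a'$ is at most $t/2$, and there $\Theta_t\le(2t)^B$. Hence, for sequences supported in $[0,\infty)$,
\begin{equation}\label{conv}
\wn{h*g}_t\le t(2t)^B\,\wn{h}_t\,\wn{g}_t .
\end{equation}
Since $D_t/m_t\le(pt)^{-1/4}\le t^{-1/20}$ by (\ref{poly}), we also have
\begin{equation}\label{small}
\theta_t(2t)^B\le t^{-B/20},\qquad \theta_t\Theta_t(a)\le t^{-B/20}\quad\mbox{for } a\le t-m_t .
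\end{equation}

\begin{prop}\label{apriori}
On the event of Lemma \ref{local}, for every $t\in[T_0,0.6n]$, both values of $B$, and every adapted pair $f$,
$$
\wn{f}_t\le t^5\Bigl(\wn{Jf}_t+\max_{a<T_0}|f_a|+\theta_t\max_{a<t}|f_a|\Bigr).
$$
\end{prop}

\begin{proof}
Put $A_1:=T_0$. As long as $t-A_i\ge D_t$, set
$$
L_i:=\lfloor\min(A_i,t-A_i)/10\rfloor,\qquad A_{i+1}:=A_i+L_i,\qquad I_i:=[A_i,A_{i+1}).
$$
This produces blocks $I_1,\ldots,I_R$, possibly none. Add $I_0:=[0,T_0)$ and $I_{R+1}:=[A_{R+1},t)$. Lemma \ref{local} applies to each $(A_i,L_i)$ with $1\le i\le R$. The construction has the following properties.
\begin{itemize}
\item The ratios $L_{i+1}/L_i$ lie in $[0.85,1.15]$, and $\Theta_t(A_{i+1})\ge1.05^B\Theta_t(A_i)$.
\item The window $[A_i,A_i+3L_i)$ lies in $[0,t)$ and meets at most four blocks. On it, $\Theta_t\le2^B\Theta_t(A_i)$.
\item For $1\le d<i$, the intervals in the last sum of (\ref{eq:local}) that meet $I_{i-d}$ have $l\lesssim0.85^{-d}$. Their coefficients $l^2$ add up to ${\mathcal O}(2^d)$.
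\end{itemize}
Let $X:=\max_{1\le i\le R}\|f\|_{I_i}/\Theta_t(A_i)$ and $Y:=\|f\|_{I_{R+1}}/\Theta_t(A_{R+1})$, with the value zero if there is no such block or it is empty. Dividing (\ref{eq:local}) by $\Theta_t(A_i)$ and maximizing over $i$ gives
\begin{align*}
X\le{}& C2^B\sqrt t\,\wn{Jf}_t+C\kappa t^3\|f\|_{I_0}\\
&+C2^Be^{-c\kappa^2}(X+Y)+C\kappa X\sum_{d\ge1}\bigl(2\cdot1.05^{-B}\bigr)^d .
\end{align*}
Because $\sqrt\kappa\le B\le\kappa$, we can fix $\kappa$ so large that the total coefficient of $X$ on the right is at most $1/2$. Moreover $A_{R+1}>t-D_t$, so $Y\le2^B\theta_t\sqrt t\max_{a<t}|f_a|$. Finally, $\wn f_t\le\max(X,Y,\max_{a<T_0}|f_a|)$. Since $t\ge T_0$ is large, the constants are absorbed into $t^5$.
\end{proof}

\begin{corollary}\label{inj}
Assume the events of Lemmas \ref{local} and \ref{seed}. If $\supp d\subseteq\supp x$ and $d_0/x_0\in\R$, then
$$
\|d\|_2\le n^{4\sqrt\kappa}\,\|d*\tilde x+x*\tilde d\|_2 .
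$$
\end{corollary}

\begin{proof}
Let $\eta:=\|d*v+u*\tilde d\|_2$, $\alpha:=d_0/u_0\in\R$ and $\beta:=\tilde d_0/v_0$. The coefficient of index $0$ gives $|\alpha+\beta|\le\eta$. The pair $f:=(d-\alpha u,\tilde d-\beta v)$ is adapted, and it satisfies $f_0=0$, $\|f\|_\infty\lesssim\|d\|_\infty$ and $\|Jf\|_\infty\lesssim n\eta$. By Lemma \ref{seed}, $|f_a|\le|(Jf)_a|$ for $a<T_0$.

Apply Proposition \ref{apriori} and (\ref{small}) with $B=\sqrt\kappa$ and $t=\lfloor0.6n\rfloor$. We obtain
$$
|f_a|\le\tau:=n^{3\sqrt\kappa}\eta+n^{-90}\|d\|_\infty\qquad(a\le0.55n).
$$
Taking $a=j_*$ in the first component and $a=n-j_*$ in the second shows that $|\alpha-\bar\beta|\le2\tau$. As $\alpha$ is real and $|\alpha+\beta|\le\tau$, both $\alpha$ and $\beta$ are ${\mathcal O}(\tau)$. Hence $d$ and $\tilde d$ are ${\mathcal O}(\tau)$ on $[0,0.55n]$. Thus $\|d\|_\infty\lesssim\tau$, which implies the claim.
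\end{proof}

\subsection{Detection of the Support}
Fix $t\in[T_0,0.6n]$. Write $K=pt$, $m=m_t$, $\ell=\ell_t$ and $Q:=\lceil\log^2K\rceil$. Let $\omega_j:=1/j$ for $m\le j\le\ell$, and $\omega_j:=0$ otherwise. To suppress the mean of the entries we use the filter
$$
({\mathcal H}y)_j:=y_j-\frac1{2Q}\sum_{1\le|i|\le Q}y_{j+i}.
$$
Let $u^-,v^-$ be the restrictions of $u,v$ to $[0,t-m)$, and let $E:=w-u^-*v^-$. Define
\begin{equation}\label{stat}
\zeta_t(u,v):=\frac1\Lambda\sum_j\omega_j\overline{v_j}\,({\mathcal H}E)_{t+j},\qquad \Lambda:=\sum_j\omega_j|v_j|^2 .
\end{equation}
This statistic is computed from $w$, $u^-$ and $v^-$ alone.

\begin{lemma}\label{detect}
With probability at least $1-Cp$, for all $t\in[T_0,0.6n]$ we have $\Lambda\ge p$ and $|\zeta_t(u,v)-u_t|\le1/(4\mu)$. The same holds with $u$ and $v$ exchanged.
\end{lemma}

\begin{proof}
It suffices to bound the failure probability for one $t$ by $Ct^{-3}$. In view of (\ref{poly}), we may discard polynomially many events of probability ${\mathcal O}(e^{-c\log^2K})$.

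For $y\in\{u,v\}$ put $c_y(s):=\sum_j\omega_j\overline{v_j}\,y_{j-s}$. We consider this sequence only for $s\ge-2m$; it vanishes for $s>\ell$. Since $t+\ell+Q<2(t-m)$, no product of two entries with indices at least $t-m$ occurs in the relevant part of $E$. Therefore
\begin{equation}\label{expand}
\Lambda\zeta_t(u,v)=\sum_{s\ge-m}\bigl(u_{t+s}\,{\mathcal H}c_v(s)+v_{t+s}\,{\mathcal H}c_u(s)\bigr).
\end{equation}

{\em Step 1: the correlations $c_y$.} Let $a_y:=\E y_1={\mathcal O}(p)$. Put $y^\circ_i:=y_i-a_y$ for $1\le i\le3\ell$, and $y^\circ_i:=0$ otherwise. By Bernstein's inequality we may assume
\begin{equation}\label{typ}
\begin{gathered}
\Lambda\asymp p\log K,\qquad \|y\|_{[0,3j]}^2+\|y^\circ\|_{[0,3j]}^2\lesssim pj\quad(m\le j\le\ell),\\
\sup_\xi\Bigl|\sum_jy_j^\circ e^{ij\xi}\Bigr|\le\sqrt{p\ell}\,\log K .
\end{gathered}
\end{equation}
For the supremum, apply it on a grid of $\ell^2$ points. Now decompose
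$$
c_y(s)=\Lambda^\circ\one_{\{y=v,\,s=0\}}+q_y(s)+r_y(s).
$$
Here $\Lambda^\circ:=\sum_j\omega_j|v_j^\circ|^2=(1+{\mathcal O}(p))\Lambda$. The quadratic part is $q_y(s):=\sum_j\omega_j\overline{v_j^\circ}\,y^\circ_{j-s}$, except that $q_v(0):=0$. The remainder is
$$
r_y(s):=\overline{a_v}\sum_j\omega_jy^\circ_{j-s}+a_y\sum_{j>s}\omega_j\overline{v_j}+y_0\,\omega_s\overline{v_s}.
$$
Let $\nabla$ denote the first difference. Young's inequality and (\ref{typ}) give
\begin{equation}\label{rem}
\|\nabla r_y\|_2\lesssim p\|\nabla\omega\|_1\|y^\circ\|_2+\|\omega v\|_2\lesssim\sqrt{p\ell}/m\lesssim pK^{-1/8}.
\end{equation}

We claim that we may also assume
\begin{equation}\label{quad}
\|q_y\|_2\lesssim p\sqrt{\log K},\qquad\|q_y\|_\infty\lesssim pK^{-1/10}.
\end{equation}
The sequences $u^\circ$ and $v^\circ$ are independent, and Theorem \ref{dec} reduces the case $y=v$ to independent factors as well. Condition on a sequence $y^\circ$ satisfying (\ref{typ}). Then
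$$
\E\|q_y\|_2^2\lesssim p\sum_j\omega_j^2\,pj\lesssim p^2\log K,\qquad \E|q_y(s)|\lesssim pK^{-1/8}.
$$
The map $v^\circ\mapsto q_y$ is real linear, with $\ell_2$ operator norm at most $\sqrt{p\ell}\,(\log K)/m\lesssim pK^{-1/8}\log K$. Theorem \ref{tal}, applied to $\|q_y\|_2$ and to each $|q_y(s)|$, proves (\ref{quad}).

{\em Step 2: the interference.} For $s\ge-m$ set
$$
\rho_y(s):=\Lambda^{-1}\bigl({\mathcal H}c_y(s)-\Lambda^\circ\one_{\{y=v,\,s=0\}}\bigr).
$$
The peak of $c_v$ contributes $2Q$ terms of size ${\mathcal O}(1/Q)$ to $\rho_v$. Also $\|{\mathcal H}r_y\|_2\le Q\|\nabla r_y\|_2$. Thus (\ref{rem}) and (\ref{quad}) yield
$$
\|\rho_y\|_\infty\lesssim\frac1{\log^2K},\qquad\|\rho_y\|_2^2\lesssim\frac1{\log K}.
$$
By telescoping,
$$
\sum_{s\ge-m}{\mathcal H}c_y(s)=\frac1{2Q}\sum_{d=1}^Q\sum_{i=0}^{d-1}\bigl(c_y(i-m)-c_y(i-m-d)\bigr).
$$
Since $Q<m$, the right side is $\lesssim Q^2(\|q_y\|_\infty+\|\nabla r_y\|_2)\lesssim\Lambda$ in modulus. Hence $|\sum_s\rho_y(s)|\lesssim1$.

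By (\ref{expand}),
$$
\zeta_t(u,v)=(1+{\mathcal O}(p))u_t+\sum_su_{t+s}\rho_v(s)+\sum_sv_{t+s}\rho_u(s).
$$
The coefficients $\rho_y$ depend only on entries of $x$ within $3\ell$ of the ends. They are independent of the entries $u_{t+s},v_{t+s}$ that occur in these sums. Given the coefficients, each of the two sums has independent terms bounded by $C/\log^2K$, mean ${\mathcal O}(p)$, and variance ${\mathcal O}(p/\log K)$. By Bernstein's inequality, its modulus exceeds $1/(10\mu)$ with probability at most
$$
C\exp\bigl(-c\min\{p^{-1}\log K,\ \log^2K\}\bigr)\le t^{-3}.
$$
This proves the lemma.
\end{proof}

\subsection{The Main Theorem}
We now combine the detector with the stability estimate.

\begin{theorem}\label{main}
For every $\mu\ge1$ there are constants $p_0,C_0>0$ and a deterministic decoder $\Delta$ with the following property. Given $b\in\R^{2N}$, $p\in[N^{-3/4},p_0]$ and $\epsilon\in(0,1)$, the decoder runs in time polynomial in the input length and $\log(1/\epsilon)$. If $x\in\C^N$ is a $(p,\mu)$-random signal, then with probability at least $1-C_0p^{1/4}$,
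\begin{equation}\label{eq:main}
\dist(\Delta(|Fx|+e),x)\le N^{C_0}\|e\|_2+\epsilon\qquad\mbox{for all } e\in\R^{2N}.
\end{equation}
If $\|e\|_2\le N^{-C_0}$, the support is recovered exactly, up to translation and reflection.
\end{theorem}

\begin{proof}
Assume the events of Lemmas \ref{local}, \ref{seed} and \ref{detect}. They depend only on $x$ and are symmetric in $u$ and $v$. The rest of the argument is deterministic.

The decoder returns $0$ if one of the steps below fails, exceeds its polynomial time bound, or produces a final output of norm greater than $2\mu\sqrt N$. Its error is then always at most $3\mu\sqrt N$. For large $C_0$ it therefore suffices to treat $\|e\|_2\le N^{-3\kappa-1}$. The Fourier transform of $(b_j^2)$, suitably scaled, gives each entry of the autocorrelation with error at most
$$
\nu:=\|e\|_2(2\|x\|_2+\|e\|_2)\le N^{-3\kappa}.
$$
The largest lag at which this estimate has modulus at least $1/2$ is $n$. So we obtain $w'$ with $\|w'-w\|_\infty\le\nu$. Normalize by setting
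$$
U:=u/u_0,\qquad V:=v/v_0,\qquad W:=U*V,\qquad W':=w'/w_0' .
$$
Then $\|W'-W\|_\infty\lesssim n\nu$, and the nonzero entries of $f^*:=(U,V)$ have moduli in $[1/\mu,\mu]$. From now on $B=\kappa$. Note that $\theta_t\ge N^{-2\kappa}\geq N^\kappa\nu$.

\medskip
{\em Step 1: initialization.} By Lemma \ref{seed}, each $W_j$ with $j\le2T_0$ is zero or a single product of modulus at least $\mu^{-2}$. Thresholding $W'$ tells which.

An index $j\in[1,T_0)$ belongs to $\supp U\cup\supp V$ exactly when $W_j\ne0$ and $j$ is not a sum of two smaller positive elements of that union. This determines the union in $[1,T_0)$ recursively. Let $j_1$ be its least element, if there is one. Replacing $x$ by $\tilde x$ if necessary, we may assume $j_1\in\supp U$. By Lemma \ref{seed}, an element $j$ of the union lies in $\supp V$ exactly when $W_{j+j_1}\ne0$. The value of the entry at $j$ is $W_j$. We thus know both supports in $[0,T_0)$, and the values there up to ${\mathcal O}(n\nu)$. Call these estimates the {\em seed}.

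\medskip
{\em Step 2: the sweep.} For $t=T_0,\ldots,\lfloor0.6n\rfloor$ we maintain the following: both supports are known in $[0,t)$, and we have an adapted pair $f^t=(U^t,V^t)$, supported in $[0,t)$, with
\begin{equation}\label{inv}
\wn{f^t-f^*}_t\le t^6\theta_t .
\end{equation}
The seed provides this for $t=T_0$. Suppose that it holds for some $t<\lfloor0.6n\rfloor$.

By (\ref{small}), $f^t$ has error at most $t^{-94}$ on $[0,t-m_t)$. Evaluate (\ref{stat}) with $W',U^t,V^t$ in place of $w,u,v$. The denominator is $\gtrsim p\ge1/t$, so the result is within $t^{-80}$ of $\zeta_t(U,V)=\zeta_t(u,v)/u_0$. By Lemma \ref{detect}, its modulus exceeds $1/(2\mu)$ exactly when $U_t\ne0$. Exchanging the two sequences decides whether $V_t\neq0$.

Put $s:=t+1$. Find an adapted pair $f=(h,g)$, supported in $[0,s)$, that agrees with the seed on $[0,T_0)$ and satisfies
\begin{equation}\label{prog}
\|h\|_\infty,\|g\|_\infty\le2\mu,\qquad\wn{h*V^t+U^t*g-U^t*V^t-W'}_s\le\theta_s .
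\end{equation}
Set $f^s:=f$. This is a convex feasibility problem. We check that it is feasible and that every solution satisfies (\ref{inv}) at time $s$.

We have $\Theta_s(a)\ge2^{-B}\Theta_t(a)$ for $a<t$, $\theta_s\ge\theta_t/2$, and $\Theta_s(t)^{-1}\le\theta_s$. Hence $\wn{f^t-f^*}_s\le s^7\theta_s$. At $f=f^*$, the sequence inside the last norm in (\ref{prog}) equals
$$
W-W'-(U-U^t)*(V-V^t).
$$
By (\ref{conv}) and (\ref{small}), its norm is at most $\theta_s/4$. Replacing the initial entries of $f^*$ by the seed adds ${\mathcal O}(n^2\nu)\le\theta_s/4$. So the feasible set contains a ball of radius $N^{-3\kappa}$ in the free variables, and the ellipsoid method finds a solution in polynomial time.

For any solution write $f-f^*=(h',g')$. Subtracting the two residuals gives $\wn{h'*V^t+U^t*g'}_s\le2\theta_s$. Using (\ref{conv}) and (\ref{small}) again,
$$
\wn{h'*V+U*g'}_s\le2\theta_s+s^{-90}\wn{f-f^*}_s .
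$$
The sequence on the left is $J(h'/v_0,\,g'/u_0)$. Proposition \ref{apriori} now yields
$$
\wn{f-f^*}_s\le Cs^5\bigl(\theta_s+s^{-90}\wn{f-f^*}_s\bigr).
$$
Therefore $\wn{f-f^*}_s\le s^6\theta_s$, which completes the induction.

\medskip
{\em Step 3: joining the two halves.} We now know $\supp x$. By (\ref{small}) and (\ref{inv}), we also know $U$ and $V$ on $[0,0.55n]$ with error at most $n^{7-\kappa/20}$. Multiply $x$ by a unimodular scalar so that $x_0>0$; this changes neither $U,V,w$ nor the conclusion of Corollary \ref{inj}. We have
$$
U_j=\frac{x_j}{x_0},\qquad\overline{V_{n-j}}=\frac{x_j}{x_n},\qquad w_0=x_0^2\,\overline{(x_n/x_0)} .
$$
The first two identities at $j=j_*$ determine $x_n/x_0$, and the third determines $x_0$. They then give all the entries of $x$. All denominators are bounded away from zero. We obtain a vector $y$ in the real linear space
$$
{\mathcal X}:=\{y:\ \supp y\subseteq\supp x,\ y_0\in\R\}
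$$
with $\|y-x\|_2\le n^{8-\kappa/20}\le n^{-5\sqrt\kappa}$.

\medskip
{\em Step 4: refinement.} Given such a $y$, solve the linear least squares problem
$$
y^+:=\mathop{\rm argmin}_{z\in{\mathcal X}}\|z*\tilde y+y*\tilde z-y*\tilde y-w'\|_2 .
$$
By Corollary \ref{inj} and Young's inequality, the map $z\mapsto z*\tilde y+y*\tilde z$ has least singular value at least $n^{-4\sqrt\kappa}/2$ on ${\mathcal X}$. The residual at $z=x$ is $w-w'-(x-y)*(\tilde x-\tilde y)$. Consequently
$$
\|y^+-x\|_2\le n^{4\sqrt\kappa+1}\bigl(\nu+\|y-x\|_2^2\bigr)\le n^{4\sqrt\kappa+1}\nu+\tfrac12\|y-x\|_2 .
$$
The iterates thus remain within $n^{-5\sqrt\kappa}$ of $x$. After ${\mathcal O}(\log(2/\epsilon))$ iterations the error is at most $2n^{4\sqrt\kappa+1}\nu+\epsilon/2$. Every step amplifies errors by at most a fixed power of $N$, and Steps 2 and 4 correct the errors of their previous iterates. So the data and iterates may be rounded to ${\mathcal O}(\log(N/\epsilon))$ bits at a further cost of $\epsilon/2$. This proves (\ref{eq:main}).
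\end{proof}

\section{Approximately Sparse Signals}

Let $\sigma_k(z)_2$ be the error of best $k$-term approximation of $z$ in the $\ell_2$ norm. Since Theorem \ref{main} holds for all noise vectors at once, it gives an estimate of the phaseless instance optimality type of \cite{GWX}, with a polynomial factor and an arbitrary tail.

\begin{corollary}
Assume the event of Theorem \ref{main}, and let $k=\|x\|_0$. For every $z\in\C^N$ that has $x$ as a best $k$-term approximation, and every $e\in\R^{2N}$,
$$
\dist(\Delta(|Fz|+e),z)\le(N^{C_0}+1)\,\sigma_k(z)_2+N^{C_0}\|e\|_2+\epsilon .
$$
\end{corollary}

\begin{proof}
We have $\bigl\||Fz|-|Fx|\bigr\|_2\le\|z-x\|_2=\sigma_k(z)_2$. Apply (\ref{eq:main}) and the triangle inequality.
\end{proof}

\begin{remark}\label{limits}{\rm
Theorem \ref{main} settles the order of the attainable sparsity in this model, but not the constants. The proof gives a very small $p_0$ and a very large $C_0$. The success probability tends to one when $k=o(N)$; at a fixed small density it is only shown to be close to one. We require bounded dynamic range, whereas the noiseless theorem of \cite{JOH} allows any continuous distribution, and their robust theorem uses a different noise model. Finally, the argument depends on the edge of the aperiodic autocorrelation. It says nothing about the periodic problem, for which experiments suggest a running time exponential in $k^2/N$ \cite{ELB}.}
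\end{remark}

\section{Appendix: Proof of Lemma \ref{local}}

Write $\hat y(\xi):=\sum_jy_je^{ij\xi}$. Integrals and convolutions in $\xi$ use the uniform probability measure on $[-\pi,\pi]$. We first show that a smooth function of a random trigonometric polynomial has small nonconstant Fourier coefficients.

\begin{lemma}\label{symbol}
Let $\HH$ be a complex Hilbert space and $K\geq2$. For $r=1,2$, let $(y^r_j)_j$ be independent i.i.d.\ sequences with $|y^r_j|\le\mu$ and $\PP(y_j^r\ne0)\le p$. Let $(z_j^r)_{j\in\Z}$ be finitely supported sequences in $\HH$ with
\begin{equation}\label{slow}
p\sum_j\|z_j^r\|^2\lesssim1,\qquad\sum_j\|z_{j+1}^r-z_j^r\|\lesssim K^{-1/2}.
\end{equation}
Put $Z(\xi):=\sum_{r,j}y_j^re^{ij\xi}z_j^r$ and $Z_*:=\sum_{r,j}\gamma_j^rz_j^r$. Here the $\gamma_j^r$ are independent centered circular complex Gaussians with the same variances as the $y_j^r$. Suppose that $\Phi:\HH\to\C$ is constant outside a ball and has bounded real derivatives of orders $0$ to $3$. Then for every $s\in\Z$,
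$$
\PP\Bigl(\Bigl|\int\Phi(Z(\xi))e^{is\xi}-\one_{\{s=0\}}\E\Phi(Z_*)\Bigr|>CK^{-1/4}\Bigr)\le Ce^{-c\sqrt K}.
$$
The constants may also depend on the radius of the ball and the derivative bounds.
\end{lemma}

\begin{proof}
We may assume that $\Phi$ is real. By (\ref{slow}), $\max\|z_j^r\|\lesssim K^{-1/2}$. Summation by parts gives $\|\E Z(\xi)\|\lesssim K^{-1/2}/|\sin\xi|$, which bounds the cost of centering the variables.

Next replace the centered variables, one at a time, by Gaussians with the same real covariance matrices. By Taylor's formula, this changes $\E\Phi$ by $\lesssim p\sum\|z_j^r\|^3\lesssim K^{-1/2}$.

It remains to make the Gaussians circular. Let $q$ be a real symmetric bilinear form of norm at most one. If $\gamma$ is centered and $\E\gamma^2=\tau$, then $\E q(\gamma z,\gamma z)$ exceeds its value for a circular variable of the same variance by
$$
\tfrac12({\rm Re}\,\tau)\bigl(q(z,z)-q(iz,iz)\bigr)+({\rm Im}\,\tau)\,q(z,iz).
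$$
For the term $(r,j)$ we have $\tau=\tau_re^{2ij\xi}$ with $\tau_r={\mathcal O}(p)$. Summation by parts and (\ref{slow}) bound the sum of these expressions by $CK^{-1}/|\sin\xi|$. Gaussian interpolation, with $q$ a multiple of the Hessian of $\Phi$, gives the same bound for the change in $\E\Phi$. Altogether,
$$
\int|\E\Phi(Z(\xi))-\E\Phi(Z_*)|\lesssim\int\min\{1,K^{-1/2}/|\sin\xi|\}\lesssim K^{-1/4}.
$$

For concentration, let $\Psi(z):=C\sqrt{1+\|z\|^2}$. For large $C$, both $\Psi$ and $\Phi+\Psi$ are convex and Lipschitz. Write $\Phi=(\Phi+\Psi)-\Psi$ and $\cos s\xi=(1+\cos s\xi)-1$, and similarly for the sine. The real and imaginary parts of the integral become signed sums of four convex functions of $(y_j^r)$. By Parseval's identity each is ${\mathcal O}(K^{-1/2})$-Lipschitz. Theorem \ref{tal} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{local}]
Fix $A,L$ and put $K:=pL$. By (\ref{poly}), $A\le(20K)^{20}$. We show that (\ref{eq:local}) fails with probability at most $CA^{-3}$; summing over $A$ and $L$ then proves the lemma. We may thus discard polynomially many exceptional events from Lemma \ref{symbol}. We use Theorem \ref{pav} with $\alpha=300$. The fixed entries $u_0,v_0$ change the vectors $Z$ below by ${\mathcal O}(K^{-1/2})$, so they do not affect the conclusion of Lemma \ref{symbol}.

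\medskip
{\em Step 1: localization.} Fix a smooth $\chi_0:\R\to[0,1]$ that equals $1$ on $[0,2]$ and is supported in $(-1,3)$. Put $\chi_j:=\chi_0((j-A)/L)$. Summation by parts gives
$$
|\hat\chi(\xi)|\lesssim\lambda(\xi):=L(1+L|\xi|)^{-4},\qquad\int\lambda\lesssim1,\qquad\int\xi^2\lambda(\xi)\lesssim L^{-2}.
$$
Let $f^\circ=(h^\circ,g^\circ)$ be the restriction of $f$ to $[A,A+L)$, and let $f^{(0)}$ be its restriction to $[A,A+3L)$. For $l\ge1$, let $f^{(l)}$ be its restriction to $[A-lL,A-(l-1)L)$. Then $\chi Jf=\sum_{l\ge0}\chi Jf^{(l)}$.

The term $\chi Jf^{(l)}$ involves only the restrictions $u^{(l)},v^{(l)}$ of $u,v$ to
$$
[(l-2)L,(l+3)L)\cap[0,A+3L).
$$
For $y\in\{u,v\}$ put $G_{y,l}^2:=K^{-1}\lambda*|\hat y^{(l)}|^2$. The Cauchy--Schwarz inequality gives the pointwise bound
\begin{equation}\label{env}
K^{-1/2}\bigl|\widehat{\chi Jf^{(l)}}\bigr|\lesssim(G_{u,l}+G_{v,l})\bigl(\lambda*|\hat f^{(l)}|^2\bigr)^{1/2}.
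\end{equation}
The last factor has $L^2$ norm ${\mathcal O}(\|f^{(l)}\|_2)$. These bounds do not require $f$ to be adapted.

Observe that $G_{y,l}(\xi)$ is the norm of the vector
$$
Z_{y,l}(\xi):=K^{-1/2}\hat y^{(l)}(\xi-\cdot)\in L^2(\lambda).
$$
Its coefficients are $z_j=K^{-1/2}e^{-ij(\cdot)}$ on an interval of length at most $5L$. Inside that interval $\|z_{j+1}-z_j\|\lesssim K^{-1/2}/L$. So (\ref{slow}) holds.

\medskip
{\em Step 2: the current and later entries.} Fix a smooth $\varphi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
$$
P_y(\xi):=K^{-1/2}\sum_{j<L}y_je^{ij\xi},\qquad Z:=(Z_{u,0},P_u,Z_{v,0},P_v),\qquad M:=\varphi(\|Z\|^2/\kappa_0^2),
$$
where $\kappa_0=\kappa_0(\mu)$ is chosen below. Consider the test function $T:=M(P_v\hat h^\circ+P_u\hat g^\circ)$ and the sesquilinear form
$$
\Gamma(f^\circ,f^{(0)}):=K^{-1/2}\int\overline T\;\widehat{\chi Jf^{(0)}} .
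$$
We regard $\Gamma$ as a matrix acting on arbitrary pairs supported in the two windows. By (\ref{env}) and the cutoff $M$, its norm is ${\mathcal O}(\kappa_0^2)$. Its entries are
$$
\int M\,\overline{P_y}\,Y_{y',a'}\,e^{i(a'-a)\xi},\qquad Y_{y',a'}(\xi):=K^{-1/2}\sum_j\chi_{j+a'}\,y'_je^{ij\xi},
$$
where $y,y'\in\{u,v\}$, $a\in[A,A+L)$ and $a'\in[A,A+3L)$.

Since $|\hat\chi|\lesssim\lambda$, the quantity $Y_{y',a'}(\xi)$ is a linear functional of $Z_{y',0}(\xi)$, of norm ${\mathcal O}(1)$ and independent of $\xi$. The sequences $u^{(0)}$ and $v^{(0)}$ are independent. Hence Lemma \ref{symbol} applies to every entry. There are three cases.
\begin{itemize}
\item If $a\ne a'$, the entry is ${\mathcal O}(K^{-1/4})$.
\item If $a=a'$ and $y\ne y'$, the Gaussian expectation vanishes, because changing the sign of one Gaussian sequence preserves $M$. The entry is again ${\mathcal O}(K^{-1/4})$.
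\item If $a=a'$ and $y=y'$, then $\chi_{j+a}=1$ for $0\le j<L$. Without $M$, the Gaussian expectation is $(L-1){\rm Var}(y_1)/K\ge0.9$. Inserting $M$ changes it by ${\mathcal O}(1/\kappa_0)$, by the Cauchy--Schwarz and Markov inequalities. We fix $\kappa_0$ so that these entries have real part at least $1/2$.
\end{itemize}

The matrix depends only on entries of $x$ at distance less than $3L$ from the ends. Since $3L\le A$ and $A+6L<n$, it is independent of the supports of $u$ and $v$ in $[A,A+3L)$.

Remove the entries of the third kind, and consider each of the four blocks $(y,y')$ separately. Label its rows and columns by the corresponding positions of $x$, and pad with zeros. This gives a square matrix of order between $3L$ and $6L$, with bounded norm and entries ${\mathcal O}(K^{-1/4})$. Restricting to adapted pairs compresses it by independent Bernoulli$(p)$ selectors. Theorem \ref{pav} therefore gives, for all adapted $f$,
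\begin{equation}\label{near}
{\rm Re}\,\Gamma(f^\circ,f^{(0)})\ge\tfrac12\|f^\circ\|_2^2-e^{-\kappa^2}\|f^\circ\|_2\|f^{(0)}\|_2 .
\end{equation}

\medskip
{\em Step 3: the exceptional frequencies.} For $y\in\{u,v\}$ set
$$
Z_y:=\bigoplus_{l\ge1}l^{-2}Z_{y,l},\qquad{\mathcal B}_y:=\{\xi:\|Z_y(\xi)\|>\kappa\},\qquad{\mathcal B}:={\mathcal B}_u\cup{\mathcal B}_v .
$$
The coefficients $z_j$ of $Z_y$ satisfy (\ref{slow}). We claim that, for all adapted $f$,
\begin{equation}\label{bad}
\int_{\mathcal B}|\hat f^\circ|^2\le Ce^{-c\kappa^2}\|f^\circ\|_2^2 .
\end{equation}
The set ${\mathcal B}$ depends on the support of $f^\circ$, so we first decouple them.

By Bernstein's inequality we may assume $\sum_j|y_j|^2\|z_j\|^2\le C$. Colour the positions of $x$ red or blue by independent fair coins. Let $Z_y^{\rm r}$ be the red part of $Z_y$. Let $h$ be either component of $f^\circ$, and let $h^{\rm b}$ be its blue part.

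Fix $x$ and $\xi\in{\mathcal B}_y$. Over the colouring, $Z_y^{\rm r}(\xi)$ has mean $Z_y(\xi)/2$ and variance ${\mathcal O}(1)$. So $\|Z_y^{\rm r}(\xi)\|\ge\kappa/4$ with probability at least $3/4$. By the symmetry of the two colours, $|\hat h^{\rm b}(\xi)|\ge|\hat h(\xi)|/2$ with probability at least $1/2$. Both occur with probability at least $1/4$. With $\Phi(z):=1-\varphi(32\|z\|^2/\kappa^2)$, we conclude that
$$
\int_{{\mathcal B}_y}|\hat h|^2\le16\,\E_{\rm col}\int\Phi(Z_y^{\rm r})\,|\hat h^{\rm b}|^2\le16\,\|h\|_2^2\;\E_{\rm col}X .
$$
Here $X\le1$ is the norm of the $L\times L$ Toeplitz matrix with symbol $\Phi(Z_y^{\rm r})$, compressed to the blue nonzero positions of $u$ or $v$ in $[A,A+L)$, according to the component chosen. It does not otherwise depend on $h$.

Now let $x$ and the colouring both be random. The red part of $y$ is an i.i.d.\ sequence of density $p/2$ in the interior. Since $\E\|Z_*\|^2\lesssim1$, the Gaussian tail bound gives $\E\Phi(Z_*)\le Ce^{-c\kappa^2}$. By Lemma \ref{symbol}, the Toeplitz matrix has diagonal entries at most $Ce^{-c\kappa^2}$, and its other entries are at most $K^{-1/5}$ in modulus. Given the red part of $x$, the blue nonzero positions occur independently, each with probability at most $p$. Theorem \ref{pav}, applied to the off-diagonal part, shows that $X\le Ce^{-c\kappa^2}$ except with joint probability $A^{-10}$.

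By Markov's inequality, outside a set of $x$ of probability $A^{-5}$, the exceptional colourings have probability at most $A^{-5}$. For these $x$, $\E_{\rm col}X\le Ce^{-c\kappa^2}+A^{-5}$. As $A\ge T_0$ is large, (\ref{bad}) follows.

\medskip
{\em Step 4: conclusion.} Splitting the integral that defines $\Gamma$, we have
$$
K^{1/2}\,\Gamma(f^\circ,f^{(0)})=\int_{{\mathcal B}^c}\overline T\,\widehat{\chi Jf}+\int_{\mathcal B}\overline T\,\widehat{\chi Jf^{(0)}}-\sum_{l\ge1}\int_{{\mathcal B}^c}\overline T\,\widehat{\chi Jf^{(l)}} .
$$
Pointwise, $|T|\lesssim|\hat f^\circ|$. On the support of $T$ we have $G_{u,0},G_{v,0}\lesssim1$. On ${\mathcal B}^c$ we have $G_{u,l},G_{v,l}\le\kappa l^2$ for $l\ge1$. Hence (\ref{env}) and (\ref{bad}) give
$$
|\Gamma(f^\circ,f^{(0)})|\lesssim\|f^\circ\|_2\Bigl(\|\chi Jf\|_2+e^{-c\kappa^2}\|f^{(0)}\|_2+\kappa\sum_{l\ge1}l^2\|f^{(l)}\|_2\Bigr).
$$
Together with (\ref{near}), this proves (\ref{eq:local}).
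\end{proof}

\end{document}
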